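\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\bG}{\mathbf G}
\newcommand{\bX}{\mathbf X}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\PU}{\operatorname{PU}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\cl}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}

\swapnumbers
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{mainthm}[equation]{Main Theorem}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{eg}[equation]{Example}

\newcounter{step}
\newenvironment{step}{\refstepcounter{step}\par\medskip\noindent\itshape Step \thestep.\ }{\par\smallskip}

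\begin{document}

\title{Topological equivalence of coset foliations without Mostow rigidity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be a lattice in a simply connected Lie group $G$, and let $X$ be a closed, connected subgroup with a dense orbit on $\Gamma\backslash G$. Assuming only that the lattices are dense in all compact semisimple quotients, we determine every topological equivalence between two such orbit foliations, up to motion along the leaves. Besides twisted affine maps, exactly two kinds of map occur. One comes from changing the metric on a hyperbolic surface. The other is the Eichler integral of a cohomology class of a real or complex hyperbolic lattice.

It follows that topologically equivalent homogeneous flows with a dense orbit are analytically conjugate, up to a constant rescaling of time, unless they have the geodesic flow of a hyperbolic $2$-orbifold as a quotient. In contrast, there are unipotent foliations that are equivalent topologically, but not smoothly.
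\end{abstract}

\maketitle

\section{Introduction}

A connected subgroup $X$ of a simply connected Lie group $G$ foliates the quotient $M=\Gamma\backslash G$ of $G$ by a lattice. We wish to find all homeomorphisms $f\colon M\to M'$ that carry one such foliation to another. A lift of $f$ induces an isomorphism of the lattices and an equivariant homeomorphism $G/X\to G'/X'$. These determine $f$ up to a homeomorphism of $M$ that preserves every leaf, so they are the objects to classify.

\begin{defn}
A \emph{triple} $(G,\Gamma,X)$ consists of a simply connected Lie group, a lattice, and a closed, connected subgroup, such that $X$ has a dense orbit on $\Gamma\backslash G$, and $\Gamma$ has dense image in every compact semisimple quotient of $G$. (The last condition is automatic if $X$ is solvable; see \S\ref{flows}.) An \emph{equivalence} of triples is a homeomorphism $\varphi\colon G/X\to G'/X'$ that is equivariant for an isomorphism $\rho\colon\Gamma\to\Gamma'$.

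For $A\subset\GL_n(\R)$, we write $\cl A$ for the identity component, in the usual topology, of the Zariski closure of the subgroup $A$. We call $A$ \emph{algebraic} if $A=\cl A$.
\end{defn}

Here are the basic maps. The first three types are real analytic, and are variants of those of H.~Bernstein and D.~Witte \cite[Ex.~1.1]{BW}.

\begin{eg}\label{basic}\mbox{}
\begin{enumerate}
\renewcommand{\theenumi}{\Alph{enumi}}
\item A \emph{translation} is a map $G/X\to G/r^{-1}Xr$ induced by $g\mapsto gr$.

\item Let $T\subset\cl{\Ad X}\subset\operatorname{Aut}G$ be a compact torus, and $\theta\colon G\to T$ a homomorphism with $\theta(\Gamma)=e$. Then $g*h=g\cdot\theta(g)^{-1}(h)$ is a new group law on $G$. It has the same left action of $\Gamma$ and the same cosets $gX$, so the identity map is an equivalence. We call it a \emph{twist}.

\item Let $G'$ be a closed subgroup of a connected Lie group $H$, with $[H,H]=[G',G']$. Let $\kappa\colon G\to H$ and $\tau\colon G\to N_H(X')$ be homomorphisms, such that $\tau(G)$ is abelian and $\Ad\tau(G)$ is precompact. A diffeomorphism $G/X\to G'/X'$ of the form $gX\mapsto\kappa(g)\tau(g)X'$ is \emph{crossed affine}.

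\item A \emph{Fuchsian map} is an equivalence in which $G=G'=\wt{\SL}_2(\R)$, and $X=X'$ is the connected diagonal or triangular subgroup. These are the classical equivalences between the geodesic flows, or the weak stable foliations, of two hyperbolic structures on a $2$-orbifold.

\item\label{eichler} Let $q$ be a homomorphism of $G$ onto $S=\SO(n,1)^\circ$ or $\PU(n,1)$, $n\ge2$, such that $q(\Gamma)$ is a lattice. Let $V\cong\R^d$ be a closed normal subgroup of $G$, on which $G$ acts by the product of a representation of $\wt S$ and a commuting representation with precompact image. For a point $\xi$ of the sphere at infinity $\partial S$, take transvections $a_t$ with attracting fixed point $\xi$, and put
$$V_\xi=\{\,v\mid a_{-t}v\text{ is bounded as }t\to+\infty\,\},\qquad V^X=\bigcap_{q(X)\xi=\xi}V_\xi .$$
There are at most two such $\xi$; if there is none, then $V^X=V$.

Let $c\colon\Gamma\to V$ be a cocycle, such that the affine action $v\mapsto\gamma v+c(\gamma)$ factors through $q(\Gamma)$. Then $\Gamma_c=\{c(\gamma)\gamma\}$ is another lattice in $G$. There is a unique measurable, equivariant assignment of a coset $b(\xi)$ of $V_\xi$ to almost every $\xi$ (Lemma~\ref{bdry}). If $V^X\subset X$, then
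$$\varepsilon(gX)=\sigma(g)\,gX,\qquad\text{where }\ \sigma(g)\in\bigcap_{q(X)\xi=\xi}b\bigl(q(g)\xi\bigr),$$
is well defined a.e., and conjugates $\Gamma$ to $\Gamma_c$. We allow several quotients $q_j$ at once, with commuting subgroups $V_j$, by adding the cocycles and adding the maps $\sigma$. If $\varepsilon$ agrees a.e.\ with a homeomorphism, we call that homeomorphism an \emph{Eichler map}. This is always the case if the lattices $q_j(\Gamma)$ are cocompact (Proposition~\ref{exist}).
\end{enumerate}
\end{eg}

\begin{mainthm}\label{main}
Let $\varphi$ be an equivalence from $(G,\Gamma,X)$ to $(G',\Gamma',X')$. After passing to finite-index subgroups of the lattices, and composing $\varphi$ with twists and translations, the following holds. There are direct factors $F_1,\dots,F_m\cong\wt{\SL}_2(\R)$ of $G$, with $m\ge0$, such that
$$G/X=\prod_{j=1}^m F_j/(X\cap F_j)\ \times\ G/X^+,\qquad X^+=XF_1\cdots F_m .$$
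There is a decomposition of $G'/X'$ of the same kind, and
$$\varphi=\varphi_1\times\cdots\times\varphi_m\times(\varepsilon\circ\alpha),$$
where each $\varphi_j$ is Fuchsian, $\varepsilon$ is an Eichler map, and $\alpha$ is crossed affine.
\end{mainthm}

For flows, the theorem gives a rigidity statement with no hypothesis on the lattices.

\begin{thm}\label{flowthm}
Let $x_t$ and $x'_t$ be one-parameter subgroups of simply connected Lie groups $G$ and $G'$, with lattices $\Gamma$ and $\Gamma'$. Suppose $x_t$ has a dense orbit on $\Gamma\backslash G$, and $f\colon\Gamma\backslash G\to\Gamma'\backslash G'$ is a homeomorphism that maps orbits onto orbits. Assume that no epimorphism $G\to\PSL_2(\R)$ sends $\Gamma$ to a lattice and $x_t$ to a hyperbolic one-parameter subgroup. Then $f=f_0\circ a$, where $a$ preserves every orbit, and $f_0$ is a real analytic diffeomorphism with $f_0(px_t)=f_0(p)x'_{\lambda t}$ for a constant $\lambda\ne0$.
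\end{thm}

The geodesic flow shows that the assumption is needed. For leaves of higher dimension, even unipotence does not give rigidity.

\begin{thm}\label{counter}
The group $G=\SL_2(\mathbb C)\ltimes\R^{3,1}$ has cocompact lattices $\Gamma$ and $\Gamma'$, and a connected unipotent subgroup $X$, such that the foliations of\/ $\Gamma\backslash G$ and $\Gamma'\backslash G$ by cosets of $X$ are ergodic and topologically equivalent, but not $C^\infty$ equivalent. There is no affine isomorphism between finite covers of the two spaces.
\end{thm}

B.~Marcus \cite{Marcus} proved topological rigidity of horocycle flows. D.~Benardete \cite{Ben} treated flows, and D.~Witte \cite{W1} treated unimodular $X$, on certain solvable groups and on the semisimple groups that satisfy Mostow rigidity. Bernstein and Witte \cite{BW} completed the solvable case. They also obtained a partial result for other groups \cite[Thm.~4.6]{BW}, which restricts $X$ and requires $\Gamma$ to be superrigid, and they left the general case open. The method of \cite{Ben,W1,BW} begins by extending $\rho$ to $G$. Our concern is with what happens when $\rho$ does not extend. Theorem~\ref{counter} shows that the conclusion of \cite[Thm.~4.6]{BW} can then be false, and the Main Theorem says what replaces it. We consider only homeomorphisms, whereas the solvable case of \cite{BW} allows maps that are coverings on the leaves. Also, for a lattice with cusps, we do not decide in general which cocycles make $\varepsilon$ continuous.

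There are related results in other categories. See \cite{BFGW} for measurable maps between actions of lattices on homogeneous spaces, \cite{LW,NW} for measurable time changes of unipotent flows, and \cite{DWWX} for Lipschitz conjugacies of affine maps.

The main new ingredient is Proposition~\ref{key}, which finds the part of an affine deformation that cannot be removed along a given one-parameter subgroup. Several ideas are borrowed. Twisting is the nilshadow construction, as used in \cite{W2,BW}, and Step~\ref{modN} below is a version of Benardete's argument. The map $b$ generalizes the boundary values of Eichler's integrals \cite{Eich}. The section $\sigma$ and its cocycle are the neutralized section and the Margulis invariant of \cite{GLM}, and the loxodromic case of Proposition~\ref{key} is akin to rigidity of the Margulis spectrum \cite{CD}. The passage from a subgroup to its normalizer comes from proofs of superrigidity \cite{Marg}.

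\section{Preliminaries}

Identities between measurable maps are understood to hold almost everywhere. Recall that $[\cl A,\cl A]=[A,A]$ for a connected Lie subgroup $A$ of $\GL_n(\R)$. We count quotients of algebraic groups by algebraic subgroups as varieties.

\subsection{Facts from ergodic theory}

\begin{thm}[Moore {\cite[Thm.~1.1]{Moore}}]\label{moore}
Let $x_t$ be a one-parameter subgroup of a connected Lie group $G$, and let $J$ be the smallest connected normal subgroup such that $\Ad x_t$ is precompact on $\mathfrak g/\mathfrak j$. In any unitary representation of $G$, every eigenvector of $x_t$ is fixed by $J$.
\end{thm}

\begin{thm}[Borel density, in the form of Dani \cite{Dani}]\label{borel}
Let $X\subset\GL_n(\R)$ be connected, and let $\cl X$ act algebraically on a real variety. If $X$ preserves a probability measure, then a cocompact, normal, algebraic subgroup of $\cl X$ fixes its support pointwise. In particular, if\/ $\Gamma$ is a lattice in a connected group $G$ and $\pi$ is a representation, then $\cl{\pi(\Gamma)}$ contains such a subgroup of $\cl{\pi(G)}$.
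\end{thm}

The next lemma is of a standard kind (cf.~\cite{BM}).

\begin{lem}\label{kron}
Let $\Gamma$ be a lattice in a connected Lie group $G$, and let $X$ be a connected subgroup with a dense orbit on $M=\Gamma\backslash G$.
\begin{enumerate}
\item $X$ has a dense orbit on $\Gamma_1\backslash G$, for each finite-index subgroup $\Gamma_1$ of\/ $\Gamma$.
\item Suppose $\Ad\Gamma$ is Zariski dense in $\Ad G$. Then every finite-dimensional $X$-invariant subspace of $L^2(M)$ consists of functions on the torus obtained by dividing $G$ by the closure of\/ $\Gamma[G,G]$. Hence $X$ is ergodic, and its eigenfunctions are multiples of characters of $G$. If $\Ad X$ is precompact, then $G$ is abelian.
\end{enumerate}
\end{lem}

\begin{proof}
Let $J$ be the closed subgroup generated by the groups of Theorem~\ref{moore}, for all $x_t\subset X$. It fixes every vector in a finite-dimensional $X$-invariant subspace. Every element of $\mathfrak x$ is elliptic on $\mathfrak g/\mathfrak j$, so $\Ad X$ is precompact there. Thus $G/J$ has a left-invariant Riemannian metric that is right $X$-invariant.

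(1) Assume $\Gamma_1$ is normal and $\Gamma gX$ is dense. Finitely many $\Gamma$-translates of the closure $B$ of $\Gamma_1gX$ cover $G$. So $B$ has interior, and is the closure of its interior. The characteristic function of the interior is $J$-invariant a.e., so $B$ is $J$-invariant. The translates of $B$ are therefore orbit closures of a group of isometries of $G/J$, so they are equal or disjoint. By connectedness, $B=G$.

(2) The identity component $J_1$ of the closure of $\Gamma J$ is normalized by $\Gamma$, hence by $G$. Replace $G$ by the universal cover of $G/J_1$, and $\Gamma$ by the corresponding lattice. Now $X$ acts on $M$ isometrically, with a dense orbit. So $M$ is a homogeneous Riemannian manifold of finite volume. It is therefore homogeneous under a compact Lie group, and $\Gamma=\pi_1(M)$ is virtually abelian. By density, $\Ad G$ is abelian. So $G$ is nilpotent, with a virtually abelian lattice, and must be abelian.
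\end{proof}

\subsection{A normal form for triples}

Given a representation $\pi$ of $G$, let $\bG=\cl{\pi(G)}$ and $\bX=\cl{\pi(X)}$, and let $\bG_u$ be the unipotent radical of $\bG$. Since $\bG$ is the product of $\pi(G)$ and a maximal torus of $\operatorname{Rad}\bG$, we have $\dim\pi(G)\ge\dim\bG_u+\dim(\bG/\operatorname{Rad}\bG)$. Call $\pi$ \emph{admissible} if the right side equals $\dim G$. Then $\pi$ is locally faithful and $\dim\bG_u=\dim\operatorname{Rad}G$. The sum of a locally faithful representation and a faithful unipotent representation of $G/[G,G]$ is admissible. Call a second representation $\kappa$ \emph{algebraic} if $\cl{(\pi,\kappa)(G)}\to\bG$ has finite kernel.

\begin{lem}\label{normal}
After finitely many twists and passages to finite-index subgroups of\/ $\Gamma$, every triple has an admissible $\pi$ with the following properties. They persist for finite-index subgroups and for conjugates of $X$.
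\begin{enumerate}
\item $\pi(\Gamma)$ is Zariski dense in $\bG$, and $\bG$ has no nontrivial central torus.
\item If $\kappa$ is algebraic and $\cl{\kappa(X)}$ acts algebraically on a variety, then every measurable $X$-equivariant map from $M$ to the variety is constant.
\end{enumerate}
\end{lem}

\begin{proof}
Theorem~\ref{borel} and the definition of a triple imply that $\cl{\pi(\Gamma)}$ is cocompact in $\bG$ and contains $[\bG,\bG]$.

Suppose we have an algebraic epimorphism $p$ from $\bX$ to a compact torus $T_0$, and a homomorphism $\theta_0\colon G\to T_0$ with $\theta_0(\Gamma)=e$. Choose a compact torus $T\subset\bX$ that $p$ maps isogenously onto $T_0$, and lift $\theta_0$ to $\theta\colon G\to T$. This is trivial on a finite-index subgroup of $\Gamma$, so it defines a twist, and $\pi^\theta(g)=\pi(g)\theta(g)^{-1}$ is a representation of the twisted group. The group $\cl{\pi^\theta(G)}$ is normal in $\bG$, and its product with $T$ is $\bG$. So $\pi^\theta$ is admissible, and we again have a triple.

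Among all triples obtainable from the given one, and all admissible $\pi$, minimize $\dim\bG+\dim\bX$. Dividing by a central torus preserves admissibility, so there is none. Let $T_0$ be the quotient of $\bG$ by the Zariski closure of $\pi(\Gamma)$ in $\bG$. Because $X$ has a dense orbit, $\bX$ maps onto $T_0$. The twist above puts $\pi^\theta(G)$ in the kernel of $\bG\to T_0$. By minimality, $T_0$ is trivial. This proves (1).

In (2), ergodicity and Theorem~\ref{borel} show that the map takes values in one orbit, on which $\cl{\kappa(X)}$ acts through a compact group. Apply Lemma~\ref{kron}(2) to matrix coefficients. It shows that the orbit is a quotient torus $T_0$ of $\cl{\kappa(X)}$, and that $X\to T_0$ extends to a homomorphism $\theta_0\colon G\to T_0$ that kills $\Gamma$. After dividing by a finite group, $T_0$ is a quotient of $\bX$. The twist puts $\pi^\theta(X)$ in the kernel of $\bX\to T_0$, so $T_0$ is trivial.
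\end{proof}

\subsection{Isomorphisms of lattices}

Consider a triple in this normal form. Let $R=\operatorname{Rad}G$ and $\Delta=\Gamma\cap R$. The identity component of the closure of $\Gamma R$ is solvable \cite[Thm.~8.24]{Rag}, and is normal by Zariski density, so it is $R$. Hence $\Delta$ and $\Gamma/\Delta$ are lattices in $R$ and $G/R$. After passing to finite index, $\Gamma/\Delta=\prod\Lambda_j$, where $\Lambda_j$ is an irreducible lattice in a simply connected group $\wt S_j$, and $\prod\wt S_j$ is the product of the noncompact factors of $G/R$. We also view $\wt S_j$ as part of a Levi subgroup of $G$. Let $q_j$ be the projection of $G$, or of $\bG$, to the adjoint group $S_j$. Call $j$ \emph{hyperbolic} if $S_j$ is $\SO(n,1)^\circ$ or $\PU(n,1)$. For all other $j$, Starkov \cite{St} proved that $H^1(\Lambda_j,\cdot)$ vanishes on all finite-dimensional real representations.

Let $\rho\colon\Gamma\to\Gamma'$ be an isomorphism between the lattices of two such triples. It preserves the largest solvable normal subgroup, which is the kernel of $\prod q_j$. By the rigidity theorem of Mostow, Prasad and Margulis \cite{Prasad,Marg}, the irreducible factors correspond, $S_j\cong S'_j$, and $q_j(\Gamma)\to q'_j(\Gamma')$ extends to an isomorphism $S_j\to S'_j$, except possibly when $S_j=\PSL_2(\R)$. Call $j$ \emph{Fuchsian} if it does not extend; its graph is then Zariski dense in $S_j\times S'_j$. For other $j$, identify $S_j$ with $S'_j$.

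\begin{prop}\label{defect}
After passing to finite index, there are a normal algebraic subgroup $N=C\times V$ of\/ $\bG'$, and an algebraic representation $\kappa\colon G\to\bG'$ that centralizes $C$, with the following properties.
\begin{enumerate}
\item $\pi'(\rho(\gamma))=c(\gamma)\kappa(\gamma)$, with $c(\gamma)\in N$.
\item $C$ is semisimple, its noncompact simple factors are covers of the $S'_j$ with $j$ Fuchsian, and $\Gamma$ is Zariski dense in $\Ad G\times\Ad C$. For Fuchsian $j$, both $q'_j\kappa$ and $\kappa(\wt S_j)$ are trivial. For other $j$, we have $q'_j\kappa=q_j$.
\item $V$ is a vector group. The $V$-component of $c$ vanishes on $\Delta$, and is not a coboundary in any nonzero quotient module of $V$.
\item $V=V^G\oplus\bigoplus V_j$, summed over hyperbolic $j$. The group $G$ acts on $V_j$ through $\wh S_j=\wt S_j\times K_j$, with $K_j$ compact and connected. The image of\/ $\Gamma$ in $\wh S_j$ is a lattice, isomorphic to $\Lambda_j$, that projects densely to $K_j$. The affine action of\/ $\Gamma$ on $V_j$ factors through $q_j(\Gamma)$.
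\item Every homomorphism $\Gamma\to\R$ agrees on $\Delta$ with a homomorphism $G\to\R$.
\end{enumerate}
\end{prop}

\begin{proof}
Map $\Gamma$ into $\bG\times\bG'$ by $(\pi,\pi'\rho)$. Let $L$, $D$, $D'$ be the groups $\cl{\,\cdot\,}$ associated with $\Gamma$, $\Delta$, $\rho^{-1}(\Delta')$. We may assume $\Gamma$ maps into $L$. Let $N$ be the identity component of the kernel of $L\to\bG$, viewed as a normal subgroup of $\bG'$.

By Theorem~\ref{borel}, the image of $D$ is cocompact in $\operatorname{Rad}\bG$ and contains $\bG_u$. On the other hand, $\dim D_u$ is at most the rank of the polycyclic group $\Delta$ \cite[Lem.~4.36]{Rag}, which is $\dim R=\dim\bG_u$. So $D_u\to\bG_u$ is an isomorphism. Therefore $(N\cap D)^\circ$ is a normal torus of $\bG'$, and must be trivial. A solvable normal subgroup of $\Gamma$ is central modulo $\Delta$, so $[L,D']\subset D$. Thus $N$ centralizes $D$ and $D'$, and hence $\bG'_u$. So $V=N\cap\bG'_u$ is central in $N$, and $N=C\times V$ with $C$ reductive and normal in $\bG'$. As there is no central torus, $C$ is semisimple.

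We have $L_u=V\times D_u$. Let $L_0$ be the product of $D_u$ and a maximal reductive subgroup of $L$. Then $L=V\rtimes L_0$, and $L_0$ contains $C$ and the image of $\Delta$. The identity component of the centralizer of $C$ in $L_0$ is a finite cover of $\bG$. Lift $\pi$ to it, and project to $\bG'$ to get $\kappa$. Then $c(\gamma)$ is in the kernel of $L\to\bG$, and it is in $N$ on a finite-index subgroup. This gives (1). The image of $L$ in $\prod(S_j\times S'_j)$ is the product of the full factors for Fuchsian $j$ and the diagonals for other $j$. This gives (2). Since $L$ is transitive on $V$ and $\Gamma$ is Zariski dense in $L$, we get (3).

The group $L$ acts on $V$ through $L/DV$, which is reductive with compact center. Let $V'$ be a nontrivial irreducible summand of $V$. Some $\Lambda_j$ acts nontrivially on it, and so has no nonzero fixed vector. By (3), $H^1(\prod\Lambda_k,V')\ne0$. The Hochschild--Serre sequence then shows that $H^1(\Lambda_j,V')\neq0$, so $j$ is hyperbolic, and that the center of $\Lambda_j$ and all other $\Lambda_k$ act trivially on $V'$. The cocycle takes $\Lambda_j$-fixed values on these subgroups, so it vanishes on them. By Zariski density, $\wt S_k$ acts trivially for $k\ne j$. Collecting the summands that belong to $j$ gives (4).

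For (5), apply the same dimension count to $(\pi,m)$, where $m\colon\Gamma\to\R$. It shows that, on a finite-index subgroup of $\Delta$, the map $m$ comes from an algebraic homomorphism $\cl{\pi(\Delta)}\to\R$. This is $\bG$-invariant and trivial on tori, so it extends to $\bG$, trivially on a maximal reductive subgroup.
\end{proof}

\subsection{Cocycles over weakly mixing flows}

Let a Lie group $Y$ act on the right on a probability space, and linearly on a finite-dimensional space $Q$. A measurable \emph{cocycle} satisfies $\omega(p,yy')=\omega(p,y)+y\,\omega(py,y')$. The \emph{coboundaries} are the cocycles $y\,d(py)-d(p)$. We call $\omega$ \emph{constant} if it is independent of $p$, and \emph{inessential} if it is cohomologous to a constant cocycle.

\begin{lem}\label{coc}
Let $x_t$ be a weakly mixing flow on $\Omega_1$.
\begin{enumerate}
\item If the coboundary of $d$ is constant on $\{x_t\}$, then $d$ is constant.
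\item If a cocycle over $Y\supset\{x_t\}$ is constant on $\{x_t\}$, then it is constant on the normalizer of $\{x_t\}$ in $Y$.
\item Let the product flow $\Omega_1\times\Omega_2$ be a factor of a probability-preserving flow $\Omega$, and let $\omega_i$ be a cocycle over $\Omega_i$. If $\omega_1+\omega_2$ is inessential over an invariant subset of\/ $\Omega$ of positive measure, then $\omega_1$ is inessential over $\Omega_1$.
\end{enumerate}
\end{lem}

\begin{proof}
By Poincar\'e recurrence, a map with zero coboundary takes values in the subspace $Q_0$ of vectors with bounded orbit. There $x_t$ preserves a Euclidean norm, so the map is constant if the flow is weakly mixing. For (1), apply this to $d(p)-d(p')$. For (2), expand both sides of $\omega(p,x_ty)=\omega(p,yx_{t'})$, and apply (1) to $\omega(\cdot,y)$.

For (3), we first note that a cocycle that becomes the coboundary of $d$ in an extension is already a coboundary. Indeed, the first sentence of the proof, applied to the fiber product, shows that the distribution $\mu$ of $d$ on a fiber lives on a coset of $Q_0$. Replace $d$ by the unique point $v$ of this coset that minimizes
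$$\int\Bigl(\sqrt{1+|v-w|^2}-\sqrt{1+|v_0-w|^2}\Bigr)\,d\mu(w).$$
This point does not depend on the base point $v_0$, and is equivariant under isometries.

By weak mixing, the measure on the invariant subset projects to a product measure, with first factor the given one. So we may assume the subset is $\Omega$. Absorb the constant in $\omega_2$. Then $\omega_1+\omega_2$ is a coboundary over $\Omega_1\times\Omega_2$. Hence $\omega_1(p,\cdot)-\omega_1(p',\cdot)$ is a coboundary over $\Omega_1^2\times\Omega_2$, so it is the coboundary of a function $D$ on $\Omega_1^2$. By (1), $D(p,p')+D(p',p'')-D(p,p'')$ is a constant, $x_t$-fixed vector. So, up to that vector, $D(p,p')=d(p)-d(p')$, and $\omega_1$ minus the coboundary of $d$ is constant.
\end{proof}

\subsection{Deformations of lattices of rank one}\label{rankone}

Let $S$ be $\SO(n,1)^\circ$ or $\PU(n,1)$, with $n\ge2$, and let $K$ be compact and connected. Let $\Lambda$ be a lattice in $\wh S=\wt S\times K$ that projects densely to $K$. A one-parameter subgroup of $\wh S$ is \emph{unbounded} if its image in $S$ is. It is then weakly mixing on $\Lambda\backslash\wh S$, by Theorem~\ref{moore}.

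Let $A=\{a_t\}$ be a group of transvections, with attracting and repelling points $\xi^\pm$, centralizer $Z$ in $\wh S$, and parabolic subgroups $P^\pm=ZU^\pm$. Normalize $a_t$ so that the weights on $\mathfrak u^+$ are $1$, or $1$ and $2$. A finite-dimensional $\wh S$-module $V$ is the sum of its weight spaces $V_\lambda$. Here $\lambda\in\frac12\mathbb Z$, and $\lambda\in\mathbb Z$ in the complex case. We have $V_{\xi^+}=V_{\ge0}$ and $V_{\xi^-}=V_{\le0}$.

Let $\Lambda$ act affinely on $V$ by a cocycle $c$. Each measurable equivariant map $\sigma\colon\wh S\to V$ gives a cocycle over $\Lambda\backslash\wh S$, namely
$$n(g,y)=g^{-1}\bigl(\sigma(gy)-\sigma(g)\bigr).$$
Changing $\sigma$ amounts to adding a coboundary to $n$.

\begin{lem}\label{bdry}
There is a unique measurable, equivariant map $b$ on $\partial S$ with $b(\xi)\in V/V_\xi$. We may choose $\sigma(g)\in b(g\xi^+)\cap b(g\xi^-)$, and then $n$ takes values in $V_{\ge0}$, $V_{\le0}$, $V_0$ on $P^+$, $P^-$, $Z$, respectively. If $\Lambda$ is cocompact, $\sigma$ may be chosen continuous.
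\end{lem}

\begin{proof}
Start with an equivariant map $s$, with cocycle $n_s$. In the cocompact case, take $s$ continuous. Otherwise, let $s=c(\gamma)$ on $\gamma\mathcal D$, where the fundamental domain $\mathcal D$ consists of a bounded part and finitely many cusps. Suppose $g\in\mathcal D$ is at large depth $r$ in a cusp and $y$ is bounded. Then $gy\in\gamma\mathcal D$ for an element $\gamma$ of the cusp group of word length $e^{O(r)}$. The cusp group acts on $V$ with polynomial growth, so $\|n_s(g,y)\|\le e^{O(r)}$. As $r$ is integrable, $\sup_y\|n_s(ga_k,y)\|$ grows subexponentially in $k$, for a.e.\ $g$.

Since $a_k$ contracts $V/V_{\ge0}$ exponentially, $s(ga_k)$ converges modulo $gV_{\ge0}$. The convergence is locally uniform in the cocompact case. For $y\in P^+$, the elements $a_{-k}ya_k$ are bounded, so $g$ and $gy$ give the same limit. This is $b(g\xi^+)$. The difference of two such maps is an $A$-equivariant map $\Lambda\backslash\wh S\to V/V_{\ge0}$, which vanishes by recurrence. Let $\sigma(g)$ be the point of $b(g\xi^+)\cap b(g\xi^-)$ that has the same $gV_0$-component as $s(g)$.
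\end{proof}

\begin{lem}\label{null}
Suppose $\Lambda$ maps Zariski densely into an algebraic group that is transitive on a variety $\mathcal B$, and $b\colon\partial S\to\mathcal B$ is measurable and equivariant. Then the preimage of every proper subvariety is null.
\end{lem}

\begin{proof}
Consider the irreducible subvarieties of least dimension whose preimages have positive measure. These preimages are essentially disjoint, and $\Lambda$ permutes them. Since $\Lambda$ is ergodic on $\partial S\times\partial S$, there is only one such subvariety. It is invariant, so it is all of $\mathcal B$.
\end{proof}

Now assume that \emph{$c$ is not a coboundary in any nonzero quotient of $V$.} The Zariski closure of the affine action then contains all translations, because a reductive group of affine maps has a fixed point. So Lemma~\ref{null} applies to $b$, with $\mathcal B$ the variety of pairs consisting of a point $\xi$ and a coset of $V_\xi$.

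\begin{prop}\label{key}
Let $x_t$ be unbounded, and let $V^x$ be the intersection of the spaces $V_\xi$ over its one or two fixed points. If $W\subset V$ is an $x_t$-invariant subspace, and $n$ is inessential modulo $W$ over $x_t$, then $W\supset V^x$.
\end{prop}

\begin{proof}
After conjugating and rescaling, $x_t=a_tk_t$ or $x_t=u_tk_t$, where $u_t\in U^+$ and $k_t$ is elliptic and commutes with the first factor. So $V^x$ is $V_0$ or $V_{\ge0}$. Choose $\sigma$ as in Lemma~\ref{bdry}. By Lemma~\ref{coc}(1), the function that makes $n$ constant modulo $W$ is itself constant modulo $W+V^x$. So we may replace $W$ by $W\cap V^x$. Both factors of $x_t$ preserve $W$, so by Lemma~\ref{coc}(2) we may discard $k_t$. It remains to prove that the following vector spaces are zero:
\begin{align*}
\Psi_0&=\{\,\psi\in V_0^*\mid \psi n\text{ is inessential over }a_t\,\},\\
\Psi_u&=\{\,\psi\in V_{\ge0}^*\mid \psi\text{ is $u_t$-invariant, and $\psi n$ is inessential over }u_t\,\}.
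\end{align*}
By the cocycle identity, $\Psi_0$ is invariant under $Z$, and $\Psi_u$ is invariant under the normalizer of $\{u_t\}$ in $P^+$.

\medskip\emph{Proof that $\Psi_0=0$.}
Let $E=\Psi_0^*$, and let $\pr\colon V\to V_0\to E$ be the projection. By Lemma~\ref{coc}(2), we can change $\sigma(g)$ by an element of $gV_0$ so that $\pr n(g,z)=e(z)$ is constant, for $z\in Z$. A cocompact central subgroup of $Z$ acts trivially on $E$. So, after a further constant change, $e$ is a homomorphism from $Z$ to the fixed vectors of $E$. For $v\in U^\pm$, the cocycle identity gives
$$\pr n(g,v)=\pr n(ga_t,a_{-t}va_t).$$
The right side tends to $0$ in measure as $t\to\pm\infty$, so $\pr n$ vanishes on $U^\pm$. We call this the \emph{contraction argument}.

Let $g_1,g_2$ range over a generic coset of $\wt S$ in $\wh S$, and write $g_1^{-1}g_2=vzv^-$ with $v\in U^+$, $z\in Z$ and $v^-\in U^-$. Comparing $\sigma(g_1)$ and $\sigma(g_2)$ with $\sigma(g_1v)$, we get
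\begin{equation}\label{cross}
\pr\Bigl(v^{-1}g_1^{-1}\bigl(\sigma(g_2)-\sigma(g_1)\bigr)\Bigr)=e(z).
\end{equation}
Here $v$ is a rational function of $g_1^{-1}g_2$ on the simply connected complexification $S_{\mathbb C}$. So, for a.e.\ $g_2$, each coordinate of the function $f_{g_2}(g_1)=e(z)$ lies in the span of $1$ and the coordinates of $\sigma(g_1)$, over the field of rational functions of $g_1$. This span is finite-dimensional.

We claim that $e$ is locally constant. Locally, a coordinate of $e(z)$ is a linear combination of functions $\log\chi_i(z)$, where the $\chi_i$ are independent algebraic characters of the centralizer of $A$ in $S_{\mathbb C}$. The $\chi_i(z)$ are rational functions on $S_{\mathbb C}$. Their divisors are linearly independent, because $S_{\mathbb C}$ has no nonconstant units. So if the coordinate is not locally constant, it has nonzero additive monodromy around some irreducible divisor. Choose generic values of $g_2$ successively, so that the corresponding translate of this divisor is not contained in the singular sets of the earlier functions $f_{g_2}$. The resulting infinite sequence of functions is linearly independent over the rational functions: in any relation, continue analytically around the divisor of the last function that occurs. This contradiction proves the claim.

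Subtract (\ref{cross}) for two generic values $g_2$ and $g_2'$. On a nonempty open set,
$$\pr\bigl((v^{-1}-v'^{-1})\,g_1^{-1}\sigma(g_1)\bigr)$$
is then a rational function of $g_1$. It depends on $\sigma(g_1)$ only through $b(g_1\xi^+)$, because $\pr\circ\,(v^{-1}-v'^{-1})$ kills $V_{\ge0}$. Restrict $g_1$ to a generic coset of $U^-$, which is a chart of $\partial S$. By Lemma~\ref{null}, the relation must be trivial: $\pr\circ\,v^{-1}=\pr\circ\,v'^{-1}$. As $(v,v')$ is generic, $\pr$ is $U^+$-invariant. It has weight $0$, so it is $\wt S$-invariant, and $E$ is a quotient module of $V$. Now $\pr n$ vanishes on $U^+$, $U^-$ and $K$, which generate $\wh S$. So $\pr\sigma$ is constant, and $c$ is a coboundary in $E$. Therefore $E=0$.

\medskip\emph{Proof that $\Psi_u=0$.}
By the Jacobson--Morozov theorem, we may assume $A$ normalizes $\{u_t\}$. If $\Psi_u\ne0$, it then contains a nonzero $\psi$ supported on one $V_\lambda$. The generator of $u_t$ has weight $1$ or $2$. In the second case it is central in $U^+$, so we may choose $\psi$ to be $U^+$-invariant. In both cases, a nonzero element of $\mathfrak u^+$ of weight $1$ kills $\psi$. By the representation theory of $\mathfrak{sl}_2$, this element maps $V_{\lambda-1}$ onto $V_\lambda$ if $\lambda\ge1$. So $\lambda$ is $0$ or $\frac12$. By Lemma~\ref{coc}(2), $\psi n$ is inessential over $A\{u_t\}$. If $\lambda=0$, this says $\psi\in\Psi_0$, which is impossible.

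So $\lambda=\frac12$ and $S=\SO(n,1)^\circ$. Divide $V$ by its summands with integer weights. Then $V_0=0$, so $\sigma$ is $Z$-invariant and $n$ vanishes on $A$. By Lemma~\ref{coc}(1), $\psi n(g,u_1)$ is a constant $k$. Thus, for a fixed generic $g$,
$$\psi\bigl(z^{-1}n(g,zu_1z^{-1})\bigr)=k\qquad\text{for a.e.\ }z\in Z.$$
The conjugates $zu_1z^{-1}$ fill an open subset of $U^+$. So, on a set of positive measure, the graph of $v\mapsto n(g,v)$ lies in a semialgebraic subset of $U^+\times V_{>0}$ whose fibers are proper affine subspaces. Hence it lies in a proper subvariety. But $b(gv\xi^-)=\sigma(g)+g\,n(g,v)+gvV_{<0}$, so this is the graph of $b$ in a chart of $\mathcal B$. This contradicts Lemma~\ref{null}.
\end{proof}

We need an analogue for Fuchsian deformations. Let $S=\PSL_2(\R)$, and let $r\colon\Lambda\to\PSL_2(\R)$ come from an isomorphism of lattices that does not extend to $S$. There is a measurable $r$-equivariant boundary map $b_r\colon\partial S\to\mathbb P^1(\R)$ (Furstenberg; see \cite{BF}), and Lemma~\ref{null} applies to its graph.

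Over $\Lambda\backslash\wh S$, or any extension of it, a \emph{frame} is a measurable $r$-equivariant map $\nu$ into $\PSL_2(\R)$. For unbounded $x_t$,
\begin{equation}\label{escape}
\nu(g)^{-1}\nu(gx_t)\to\infty\quad\text{in measure.}
\end{equation}
For the frame that equals $r(\gamma)$ on $\gamma\mathcal D$, this holds because $r(\Lambda)$ is discrete. Changing the frame does not affect it.

A \emph{direction} is a measurable, $r$-equivariant, $x_t$-invariant map $\eta$ into $\mathbb P^1(\R)$. Lift it equivariantly to $\hat\eta$, with values in $(\R^2\setminus0)/\pm$, and define a cocycle $\beta_\eta$ by $\hat\eta(gx_t)=e^{\beta_\eta(g,x_t)}\hat\eta(g)$. The directions $\eta^\pm(g)=b_r(g\xi^\pm)$ give cocycles $\beta^\pm$ over $P^\pm$. Where two directions differ, we can normalize their lifts to have determinant $\pm1$. Hence, for $x_t\subset P^+$, the cocycle $\beta_\eta$ is cohomologous to $\beta^+$ on the set $\{\eta=\eta^+\}$, and to $-\beta^+$ on its complement.

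\begin{prop}\label{fuchs}
Let $x_t\subset P^+$ be unbounded. Suppose $\wt S$ acts trivially on $V$, and $\psi\in V^*$ is $x_t$-invariant \textup(possibly zero\textup). Then $\beta^++\psi n$ is not inessential over $x_t$.
\end{prop}

\begin{proof}
Otherwise it is inessential over $A$, by at most two applications of Lemma~\ref{coc}(2). For $y\in\wt S$, $\psi n(g,y)$ is the increment of the function $\psi(g^{-1}\sigma(g))$. So there is a function $h$ on $\wh S$, with $\Lambda$-invariant increments along $\wt S$, such that $\beta^+(g,a_t)+h(ga_t)-h(g)=kt$ for a constant $k$. We have $\eta^+\ne\eta^-$ by Lemma~\ref{null}. Normalize $\det(\hat\eta^+,\hat\eta^-)=\pm1$, and put $w^\pm=e^{\pm h}\hat\eta^\pm$. By the contraction argument, $w^\pm(ga_tv)=e^{\pm kt}w^\pm(g)$ for $v\in U^\pm$.

Fix a generic $g$, and let $g_1=g\left(\begin{smallmatrix}1&0\\x&1\end{smallmatrix}\right)$ and $g_2=g\left(\begin{smallmatrix}1&y\\0&1\end{smallmatrix}\right)$, for small $x,y$. Then $g_1^{-1}g_2\in U^+a_tU^-$ with $e^{-t/2}=1-xy$, so
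$$\det\bigl(w^+(g_1),w^-(g_2)\bigr)^2=(1-xy)^{4k}.$$
The left side is a sum of three products of a function of $x$ and a function of $y$. By the binomial series, $4k$ is a nonnegative integer. Dividing the equations for two generic values of $y$ gives a nontrivial algebraic relation between $x$ and $b_r(g_1\xi^+)$. This contradicts Lemma~\ref{null}.
\end{proof}

\section{Proof of the Main Theorem}

Put both triples in the normal form of Lemma~\ref{normal}, translate so that $\varphi(X)=X'$, and apply Proposition~\ref{defect}. Let $H$ be the universal cover of $\bG'$. It contains $G'$ as a closed normal subgroup. Let $Y\subset H$ be the connected subgroup that covers $\bX'$; then $[Y,Y]\subset X'\subset Y$. We lift $\kappa$ and $V$ to $H$ without changing notation. Let $\Phi\colon G\to\bG'/\bX'$ be the map induced by $\varphi$.

For hyperbolic $j$, put $M_j=\Lambda_j\backslash\wh S_j$. The subgroup $\wt S_j$ of $G$ is ergodic on $M_j$ and trivial on the other $M_k$. So $\prod M_j$, with product measure, is a factor of $M$. Lemma~\ref{coc}(3) will always be applied with $\Omega_1=M_j$ and $\Omega_2=\prod_{k\ne j}M_k$, along a one-parameter subgroup of $X$ that is unbounded in $S_j$.

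There are enough such subgroups. The group $q_j(X)$ is unbounded, because $X$ has a dense orbit. If it has two fixed points, it contains a loxodromic one-parameter subgroup. If it has one, it contains a parabolic one. If it has none, it has a noncompact Levi factor, so it contains parabolic one-parameter subgroups with different fixed points. Hence, for any $\wh S_j$-module $Q$,
\begin{equation}\label{span}
Q^X\text{ is the sum of the spaces }Q^x,\text{ for unbounded }x_t\subset X.
\end{equation}

\begin{step}\label{modN}
We have $\kappa(X)\subset N\bX'$, and $\Phi(g)\in N\kappa(g)\bX'/\bX'$ for all $g$.
\end{step}
The map $g\mapsto\kappa(g)^{-1}\Phi(g)$ induces a continuous $X$-equivariant map from $M$ to $\bG'/N\bX'$. It is constant by Lemma~\ref{normal}(2), and its value at $e$ is the identity coset.

\begin{step}
The product $K$ of the compact factors of $C$ is contained in $\bX'$.
\end{step}
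Let $F$ be the product of the other factors. Using $c$, embed $\Gamma$ as a lattice in $G\times(C/F)$. Its adjoint image is Zariski dense, and $X\times(C/F)$ has a dense orbit. The map $(g,k)\mapsto(k\kappa(g))^{-1}\Phi(g)$ is an equivariant map from the quotient to $\bG'/FV\bX'$. By Theorem~\ref{borel} and Lemma~\ref{kron}(2), it factors through a torus, so it is $K$-invariant. Hence $\bX'\cap N$ maps onto $C/F$, and so does a compact semisimple subgroup of $\bX'\cap N$. The Lie algebra of that subgroup has no component in $\mathfrak f$ or $V$, so the subgroup is $K$.

\medskip
For Fuchsian $j$, let $Y_j=q'_j(\bX')$. Let $\mathcal J$ be the set of those $j$ with $Y_j\ne S'_j$.

\begin{step}\label{fstep}
For Fuchsian $j$, the group $Y_j$ is not unipotent, and the connected subgroup that covers it in the $j$th factor of $C$ lies in $\bX'$. For $j\in\mathcal J$, the map $G\to S'_j/Y_j$ induced by $\Phi$ factors through $\wt S_j$.
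\end{step}
Let $j\in\mathcal J$. As $Y_j$ is unbounded, it fixes one or two points of $\mathbb P^1(\R)$. Through $\Phi$, each fixed point gives a continuous, $X$-invariant direction $\eta_j$ on $G$. Suppose $\eta_j$ is not constant on some fiber of $G\to\wt S_j$. The fiber is connected, so $\eta_j$ takes three values on it. We then have three distinct directions on a nonempty, open, invariant subset of the triple fiber product of $M$ over $\Lambda_j\backslash\wt S_j$. They determine an $X$-invariant frame, contrary to (\ref{escape}). So $\eta_j$ is a function on $\wt S_j$.

Write $\Phi(g)=\nu(g)\kappa(g)\bX'$, where $\nu(g)\in N$ is measurable and $\nu\kappa$ is $\Gamma$-equivariant. Then
$$\omega(g,x)=\bigl(\nu(g)\kappa(g)\bigr)^{-1}\nu(gx)\kappa(gx)\ \in\ \bX'\cap N\kappa(x),$$
and $q'_j\omega$ is the cocycle of the frame $q'_j\nu$. Put $I=\bX'\cap N$.

Suppose $Y_j=S'_j$. Then $q'_j(I)$ is trivial or is $S'_j$. If it is trivial, $q'_j\omega$ is constant. Otherwise, a simple ideal of a Levi subalgebra of $I$ maps onto $\mathfrak s'_j$. If this ideal is $\mathfrak s'_j$, we are done with $j$. If not, it also maps onto another Fuchsian factor $\mathfrak s'_k$. The image of $I$ in $S'_j\times S'_k$ is then the graph of an isomorphism. The graph is its own normalizer, so it contains the image of $\bX'$, and $q'_j\omega$ is identified with $q'_k\omega$.

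In the two unwanted cases, take $x_t\subset X$ unbounded in $S_j$. By (\ref{escape}), the constant cocycle is unbounded, or, respectively, $x_t$ is unbounded in $S_k$. So there is a direction $\eta$ for the $j$th factor, such that $\beta_\eta$ is constant or cohomologous to a cocycle over $M_k$. On an invariant set of positive measure, $\beta_\eta$ is cohomologous to $\beta_j^+$ or $-\beta_j^+$. This contradicts Lemma~\ref{coc}(3) and Proposition~\ref{fuchs}.

For $j\in\mathcal J$, let $\chi_j\colon\bX'\to\R$ be the logarithm of the modulus of the eigenvalue at a chosen fixed point of $Y_j$. Then $\chi_j\omega$ is cohomologous to the cocycle $\beta_{\eta_j}$ over $M_j$. If $\sum k_j\chi_j$ vanishes on $I$, then $\sum k_j\chi_j\omega$ is constant. So every $k_j$ is $0$, by Lemma~\ref{coc}(3) and Proposition~\ref{fuchs}. Thus the $\chi_j$ are linearly independent on a maximal split torus of $I$, which lies in $C$. Since $I$ contains the Fuchsian factors with $j\notin\mathcal J$, a dimension count shows that the Lie algebra of $I$ contains a split Cartan subalgebra of each $\mathfrak s'_j$. That subalgebra generates the Lie algebra of $Y_j$ as an ideal. Finally, $Y_j$ is now the identity component of the stabilizer of its fixed points, so the last assertion follows from the first paragraph.

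\medskip
We now work in $H=\wt C\times H_0$. The simple factors of $\wt C$ other than the $\wt S'_j$, $j\in\mathcal J$, lie in $[Y,Y]\subset X'$. They act trivially on $G'/X'$, and we discard them. Thus
$$H=\prod_{j\in\mathcal J}\wt S'_j\times H_0,\qquad Y=\prod_{j\in\mathcal J}Y_j\times Y_0,\qquad V\kappa(G)\subset H_0 .$$
The map $g\mapsto\varphi(gX)Y$ has components $\varphi_j\colon\wt S_j\to\wt S'_j/Y_j$. By Step~\ref{modN} and connectedness, its last component is $v(g)\kappa(g)Y_0$, with $v(g)\in V$. Here $v(g)$ is well defined and continuous modulo $gW$, where $W$ is the subspace $V\cap Y_0$, and $G$ acts on $V$ through $\kappa$.

For hyperbolic $j$, let $V_j^+=V_j\oplus H_1(\Lambda_j,\R)$. Give it the cocycle whose components are $c$ and the abelianization map. It satisfies the hypothesis of Proposition~\ref{key}. Choose $\sigma_j$, with cocycle $n_j$, as in Lemma~\ref{bdry}, taking the fixed points of $q_j(X)$ among $\xi^\pm$. Then $n_j$ takes values in $(V_j^+)^X$ on $X$. By Proposition~\ref{defect}, there is an equivariant surjection $\iota\colon\bigoplus V_j^+\to V$ that is the identity on each $V_j$ and sends the sum of these cocycles to the $V$-component of $c$. Let $\sigma$ be the sum of the $V_j$-components of the $\sigma_j$.

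\begin{step}\label{vstep}
$W$ contains $V^G$ and every $V_j^X$. After a translation, $\kappa(X)\subset Y_0$, and $v(g)\equiv\sigma(g)$ modulo $gW$.
\end{step}
Write $\kappa(x)\in e(x)Y_0$, with $e(x)\in V/W$. The function $d(g)=g^{-1}\bigl(v(g)-\sum\iota\sigma_j(g)\bigr)$ is a map $M\to V/W$. Because $\varphi(gxX)=\varphi(gX)$, we have
$$d(g)-x\,d(gx)=e(x)+\sum_j\iota n_j(g,x)\qquad\text{in }V/W .$$
By Lemma~\ref{coc}(3), Proposition~\ref{key} and (\ref{span}), $\iota$ maps each $(V_j^+)^X$ into $W$. This is the first assertion, and it shows that the sum vanishes. So $d$ is equivariant for the affine action of $\kappa(X)$ on $V/W$, and is constant by Lemma~\ref{normal}(2). This constant has a representative in $\bigoplus V_j\subset[H,H]\subset G'$. Conjugating $X'$ by it makes $d=0$, and then $e=0$.

\begin{step}\label{astep}
$X'$ contains $Y_j$ for all $j\in\mathcal J$, and contains every $V_j^X$. After a translation,
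\begin{equation}\label{formula}
\varphi(gX)=\prod_{j\in\mathcal J}\varphi_j(g)\cdot\sigma(g)\,\kappa(g)\,\tau(g)\,X',
\end{equation}
where $\tau$ is a homomorphism from $G$ to $\exp\mathfrak t\subset Y$, and $\mathfrak t$ is the Lie algebra of a maximal compact torus of $\bX'$.
\end{step}
Write $\rho(\gamma)=c_1(\gamma)\kappa(\gamma)\zeta(\gamma)$, where $c_1(\gamma)\in\prod\wt S'_j\times\bigoplus V_j$ lifts the corresponding components of $c(\gamma)$, and $\zeta(\gamma)\in H_0$ is central. For $\gamma\in\Delta$, the image of $\zeta(\gamma)$ in $\bG'$ has finite order. Step~\ref{vstep} and the equivariance of $\varphi$ and $\sigma$ show that $\zeta(\gamma)\in Y_0$. The center of $\wt S'_j$ acts freely on $\wt S'_j/Y_j$, so the equivariance of $\varphi_j$ shows that the $\wt S'_j$-component of $\rho$ factors through $\Lambda_j$.

The group $Y/X'$ is connected and abelian. Let $\mathfrak a$ be its Lie algebra, which is also its universal cover. Define
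$$\mathcal P=\Bigl\{\,(g,\nu)\in G\times\prod\wt S'_j\times V\ \Bigm|\ \varphi(gX)\subset\nu\kappa(g)Y\,\Bigr\}.$$
This is a principal bundle over $G$ with contractible group $\prod Y_j\times W$, so it is simply connected. Hence the map $(g,\nu)\mapsto(\nu\kappa(g))^{-1}\varphi(gX)\in Y/X'$ lifts to a continuous map $\mathcal P\to\mathfrak a$.

Three groups act on $\mathcal P$. The lattice multiplies $g$ by $\gamma$, and $\nu\kappa(g)$ by $c_1(\gamma)\kappa(\gamma)$. The group $X$ multiplies $g$ on the right. The structure group multiplies $\nu\kappa(g)$ on the right. Each action changes the map to $Y/X'$ by a constant, so it changes the lift by a homomorphism into $\mathfrak a$. For $\Gamma$, this homomorphism is a lift $m$ of $\zeta$. For the structure group it is $-\ell$, where $\ell$ lifts the natural map to $Y/X'$.

Choose a measurable equivariant lift $\nu_j\colon\wt S_j\to\wt S'_j$ of each $\varphi_j$. Evaluate the map $\mathcal P\to\mathfrak a$ on the equivariant section $\nu=\bigl((\nu_j),\sigma\bigr)$, and call the result $u$. Then $u(\gamma g)=u(g)+m(\gamma)$. By Proposition~\ref{defect}(5), we have $m=m_0+\sum m_j$, where $m_0$ is a homomorphism on $G$ and $m_j$ is linear on $H_1(\Lambda_j,\R)$. Extend $m_j$ by zero on $V_j$. Then $u-m_0-\sum m_j\sigma_j$ is a function on $M$. Its coboundary over $X$ is a constant minus
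$$\sum_{j\in\mathcal J}\beta_{\eta_j}\,k_j+\sum_j\psi_jn_j .$$
Here $k_j\in\mathfrak a$ is defined by $\ell=\chi_jk_j$ on $Y_j$, and $\psi_j=\ell\oplus m_j$ on $(V_j^+)^X=V_j^X\oplus H_1(\Lambda_j,\R)$. The map $\psi_j$ is $X$-invariant.

Apply any linear functional on $\mathfrak a$. By Lemma~\ref{coc}(3), the contribution of each $j$ is inessential along every $x_t\subset X$ that is unbounded in $S_j$. For Fuchsian $j$, the group $\wt S_j$ acts trivially on $V_j^+$, so Proposition~\ref{fuchs} gives $k_j=0$. Then Proposition~\ref{key} and (\ref{span}) give $\psi_j=0$ for all $j$. Thus $Y_j$ and $V_j^X$ lie in $X'$, and $m=m_0$.

Now $u-m_0$ is a function on $M$ with constant increments along $X$. By recurrence and ergodicity, it is constant. This gives (\ref{formula}), with $\tau(g)X'$ the image of $m_0(g)$, up to right multiplication by a constant $r\in Y$. Reducing modulo $G'$ shows $r\in G'$, so a translation removes it.

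Finally, a linear functional on $\mathfrak a$ that kills the image of $\mathfrak t$ integrates to a homomorphism $\bX'\to\R$. This kills elements of finite order, so the functional kills $m(\Delta)$. Since $\Delta$ spans $G/[G,G]$, the map $m_0$ takes values in the image of $\mathfrak t$. Lift it to a homomorphism $G\to\mathfrak t$, and exponentiate to obtain $\tau$.

\begin{step}
$\varphi$ has the asserted form.
\end{step}
Apply the preceding steps to $\varphi^{-1}$ as well. For Fuchsian $j$, they show that $F_j=\wt S_j$ is a direct factor of $G$, along which $X$ splits. If $j\in\mathcal J$, then $\varphi_j$ is $X$-invariant and nonconstant, so $F_j\not\subset X$. The converse holds by symmetry. In (\ref{formula}), none of $\sigma$, $\kappa$, $\tau$ involves $F_j$, once we drop the terms of $\sigma$ with Fuchsian index. We may drop those, because for them the normal subgroup $V_j=V_j^X$ lies in $X'$. So $\varphi=\prod_{j\in\mathcal J}\varphi_j\times\varphi_0$, and every factor is a homeomorphism. By dimension, each $\varphi_j$ is a Fuchsian map.

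For non-Fuchsian hyperbolic $j$, Step~\ref{modN} and its counterpart for $\varphi^{-1}$ show that $q_j(X)$ and $q'_j(X')$ have the same Zariski closure. So they have the same fixed points in $\partial S_j$, which $\tau(G)$ also fixes. Therefore (\ref{formula}) says $\varphi_0=\varepsilon\circ\alpha$ a.e. Here $\alpha(gX^+)=\kappa(g)\tau(g)X'^+$, and $\varepsilon$ is the map of Example~\ref{basic}(\ref{eichler}) from $\Gamma'_{-c}$ to $\Gamma'$, formed with the components of $c$ in these $V_j$.

Let $\Xi$ be the product of the $S_j$-orbits of the ordered sets of fixed points. Both $G/X^+$ and $G'/X'^+$ fiber over $\Xi$. The maps $\alpha$ and $\varepsilon$ respect the fibrations, so $\varphi_0$ does too. On almost every fiber, $\varepsilon$ is a homeomorphism, so $\varphi_0=\varepsilon\circ\alpha$ on the whole fiber, and $\alpha$ is bijective there. But $\alpha$ intertwines left translation by $g$ with $yX'^+\mapsto\kappa(g)y\tau(g)X'^+$, and these actions cover a transitive action on $\Xi$. So $\alpha$ is a bijection of constant rank, hence a diffeomorphism. Then $\varepsilon$ agrees a.e.\ with the homeomorphism $\varphi_0\circ\alpha^{-1}$, so it is an Eichler map.\qed

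\section{Flows and unipotent foliations}\label{flows}

Suppose $X$ is solvable and has a dense orbit, and let $K$ be a compact semisimple quotient of $G$. The closure of the image of $X$ is a torus, and it is transitive on the quotient of $K$ by the closure of $\Gamma$. That quotient has finite fundamental group, so it is a point. Thus the density condition in the definition of a triple holds.

\begin{proof}[Proof of Theorem~\ref{flowthm}]
Assume $\dim G>1$, as the other case is trivial. The subgroup $X=\{x_t\}$ is closed. Otherwise its closure would be a torus that is transitive on $M$, and $G$ would be that torus. The same holds for $X'$, so \S3 applies to the equivalence induced by $f$.

The tori used for twisting centralize $X$. So twisting does not change the flow. Such a torus acts trivially on any quotient $\PSL_2(\R)$ in which $x_t$ is hyperbolic, so twisting also preserves the hypothesis. A Fuchsian index would make $X$ the diagonal subgroup of $F_j$, so there is none. Since $X'$ is one-dimensional, $C$ is therefore trivial.

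We claim that every $V_j$ is zero. Suppose $V_j\ne0$. As $X'$ is unbounded in $S'_j$ and contains $V_j^X$, we have $V_j^X=0$. So $q_j(x_t)$ is loxodromic, and $0$ is not a weight of $V_j$. The weights of an irreducible module form an unbroken symmetric string, so all weights lie in $\frac12+\mathbb Z$. Hence $S_j=\SO(n,1)^\circ$, and $n\ge3$ by hypothesis. Since $Y$ is abelian, $x_t$ fixes $W$ pointwise, so $W$ has zero projection to $V_j$. By Step~\ref{vstep}, the $V_j$-component of $\sigma$ is continuous. So $b(\xi)$ is defined, equivariantly, for \emph{every} $\xi$.

Pass to a torsion-free lattice. Represent the class of $c$ in $V_j$ by the $1$-form $ds$, where $s\colon\mathbb H^n\to V_j$ is smooth and equivariant. Near a cusp $\xi=\infty$, use coordinates $(y,h)$ on the upper half-space. The cusp group preserves $b(\xi)$, which is a coset of the sum of the spaces of weight at least $\frac12$. So we may take $s$ to be independent of $h$ there, with values in $b(\xi)$. In the standard metric on the flat bundle, $|ds|=O(h\cdot h^{-1/2})$. The volume form is $h^{-n}\,dy\,dh$, so $ds$ is square-integrable, because $n\ge3$.

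Raghunathan \cite{Rag65} showed that the zeroth-order term of the Matsushima--Murakami formula is positive definite on $1$-forms with values in an irreducible $\mathfrak{so}(n,1)$-module, $n\ge3$, unless the highest weight is an integer multiple of that of the standard module. Those exceptions have integer weights, so they do not occur here. The statement is local, so it is unaffected by the orthogonal local system that comes from $K_j$. Thus the Laplacian on compactly supported $1$-forms has a positive lower bound. On a complete manifold, this implies that closed, square-integrable $1$-forms are exact \cite[Thm.~3.22]{Gar}. So $c$ is a coboundary in $V_j$, contrary to Proposition~\ref{defect}(3). This proves the claim.

Now $\varphi$ is induced by $f_0(g)=\kappa(g)\tau(g)$, and $\rho=\kappa\zeta$ on $\Gamma$. Since $Y$ is abelian and contains $\kappa(X)$,
$$f_0(gx_t)=f_0(g)\,x'_{\lambda t},\qquad f_0(\gamma g)=\rho(\gamma)f_0(g)\,\zeta(\gamma)^{-1}\tau(\gamma).$$
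By Step~\ref{astep}, $\zeta(\gamma)^{-1}\tau(\gamma)\in X'$, and its adjoint image is elliptic. So it is trivial unless $\Ad X'$ is precompact. In that case $G'$ is abelian by Lemma~\ref{kron}, so $\bG'=H=G'$, and $\zeta$ and $\tau$ are trivial anyway. Thus $f_0$ is equivariant. We have $\lambda\ne0$, since otherwise the dense orbit would make $f_0$ constant. Hence $f_0$ is an analytic diffeomorphism.

So far, equivariance is known for a finite-index subgroup $\Gamma_1$ of the original lattice, which we may take to be normal. For any $\gamma$, the conjugacy $g\mapsto\rho(\gamma)^{-1}f_0(\gamma g)$ also induces $\varphi$. So it differs from $f_0$ by a time shift that is constant on orbits, hence constant. These constants form a homomorphism $\Gamma/\Gamma_1\to\R$, so they vanish. Thus $f_0$ descends to $\Gamma\backslash G$, and $a=f_0^{-1}\circ f$ preserves every orbit.
\end{proof}

We finish by showing that Eichler maps do occur.

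\begin{prop}\label{exist}
In Example~\ref{basic}\textup(\ref{eichler}\textup), suppose $q(\Gamma)$ is cocompact and $V^X\subset X$. Then, for every $c$, the map $\varepsilon$ is induced by a homeomorphism $\Gamma\backslash G\to\Gamma_c\backslash G$ that takes leaves onto leaves.
\end{prop}

\begin{proof}
Take $\sigma$ continuous, as in Lemma~\ref{bdry}, with the fixed points of $q(X)$ among $\xi^\pm$. Put $f(g)=\sigma(g)g$. Since $\sigma$ is constant on cosets of $V$, this is a homeomorphism of $G$. We have $f(\gamma g)=c(\gamma)\gamma f(g)$. For $x\in X$, we have $f(gx)=f(g)\,n(g,x)\,x$, with $n(g,x)\in V^X\subset X$. The inverse $g\mapsto\sigma(g)^{-1}g$ preserves cosets of $X$ for the same reason. The proof for several quotients is identical.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{counter}]
Let $V=\R^{3,1}$, with the form $x_1^2+x_2^2+x_3^2-7x_4^2$, which is anisotropic over $\mathbb Q$. Let $\Lambda\subset\SL_2(\mathbb C)$ be a torsion-free subgroup of finite index in the stabilizer of $\mathbb Z^4$. It is cocompact. We may choose it so that $\Lambda\backslash\mathbb H^3$ contains an embedded, two-sided, totally geodesic surface, and then $H^1(\Lambda,V)\ne0$ \cite{JM}. Choose a cocycle $c$ whose class is not in $H^1(\Lambda,\mathbb Q^4)$. Put
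$$\Gamma=\Lambda\ltimes\mathbb Z^4,\qquad\Gamma'=\Gamma_c,\qquad X=U^+\ltimes V_{\ge0}.$$
The two foliations are ergodic by Theorem~\ref{moore}, and topologically equivalent by Proposition~\ref{exist}.

Suppose an automorphism of $G$ maps a finite-index subgroup of $\Gamma$ into $\Gamma_c$. It sends $\Lambda$ into a Levi subgroup, which fixes a point of $V$. So, on a finite-index subgroup, $c$ is cohomologous to an integral cocycle. By transfer, its class is rational, which is a contradiction. So there is no affine isomorphism of finite covers.

Now let $\varphi$ come from a $C^\infty$ equivalence. The natural representation of $G$ is already in normal form. By the preceding paragraph, the group $N$ of Proposition~\ref{defect} is nontrivial, so $N=V$. Since $X\cap V=V_{\ge0}$, formula (\ref{formula}) shows that the associated boundary map $b$ is smooth. Choose $A$ so that a loxodromic element $\gamma$ of the lattice lies in $Z$ and has attracting point $\xi^+$. For $x\in\mathfrak u^-$, put $y(x)=\exp(-x)\,b(\exp x\cdot\xi^+)\in V/V_{\ge0}$. By equivariance, $y(\gamma x)-\gamma y(x)$ is a polynomial in $x$. So, for large $r$,
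$$D^ry(x)=\gamma^{-k}\,D^ry(\gamma^kx)\circ(\gamma^k)^{\otimes r}\longrightarrow0\qquad\text{as }k\to\infty,$$
because $\gamma$ contracts $\mathfrak u^-$. Thus $y$ is a polynomial, which contradicts Lemma~\ref{null}.
\end{proof}

\end{document}
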